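\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,esint,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\capp}{\operatorname{Cap}}
\newcommand{\Deg}{\mathsf{Deg}}
\newcommand{\Thin}{\mathsf{Thin}}
\newcommand{\BA}{\mathsf{BA}}

\title[Carleson's conjecture with the volume alone]{Carleson's $\ve^2$ conjecture with the volume alone, and harmonic measure in arbitrary domains}
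\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We replace Carleson's coefficient by the deviation from $1/2$ of the proportion of a ball occupied by a domain $\Omega\subset\R^{n+1}$. This quantity does not control flatness. We prove that, for an arbitrary domain, harmonic measure is nevertheless absolutely continuous and rectifiable on the set where the associated square function is finite. For NTA domains this set coincides, up to $\HH^n$-measure zero, with the set of tangent points. We also prove the eigenvalue version of Carleson's conjecture proposed by Allen, Kriventsov and Neumayer. The proofs rest on a rectifiability criterion for approximate zeros of band-limited functions, valid in every codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article asks how little of a domain a Carleson-type coefficient needs to see for the $\ve^2$ conjecture to remain true. The answer is that the volume is enough.

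Let $\Omega_1$ and $\Omega_2$ be the two sides of a planar Jordan curve. Let $\theta_i(x,r)$ be the angle of the longest arc of $\Omega_i\cap\partial B(x,r)$, and put $\ve(x,r)=\max_i|\pi-\theta_i(x,r)|$. In their study of the two harmonic measures of the curve, Bishop, Carleson, Garnett and Jones \cite{BCGJ} found that $\int_0^1\ve(x,r)^2\frac{dr}r<\infty$ at $\HH^1$-almost every tangent point. Carleson conjectured the converse, and Jaye, Tolsa and Villa proved it \cite{JTV}.

Fleschler, Tolsa and Villa \cite{FTV1,FTV2} extended the theory to disjoint sets $\Omega_1,\Omega_2\subset\R^{n+1}$ by means of two coefficients. Write $S(x,r)=\partial B(x,r)$. The first is
\[
\ve_n(x,r)=r^{-n}\inf_H\HH^n\Big(S(x,r)\cap\big((H\setminus\Omega_1)\cup(H^c\setminus\Omega_2)\big)\Big),
\]
where $H$ runs over half-spaces with $x\in\partial H$. For the second, suppose that the sets are open. Let $\lambda_i(x,r)$ be the first Dirichlet eigenvalue of $\Omega_i\cap S(x,r)$, rescaled to $\bS^n$, and define $\alpha_i\geq0$ by $\lambda_i=\alpha_i(\alpha_i+n-1)$. Then
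\[
a(x,r)=\min\{1,\alpha_1(x,r)+\alpha_2(x,r)-2\}
\]
is the deficit in the Friedland--Hayman inequality \cite{FH}. They proved that $\ve_n^2\lesssim a$, that the set where $\int_0^1\ve_n^2\frac{dr}r<\infty$ is $n$-rectifiable, and that, under a capacity density condition, $\int_0^1a\frac{dr}r<\infty$ characterises tangent points almost everywhere. Casey, Tolsa and Villa \cite{CTV} obtained the quantitative counterpart for Ahlfors regular boundaries. H\"older regularity is treated in \cite{Ca,CET,TW}.

Both $\ve_n$ and $a$ measure flatness: they are small only if the sphere is split into two approximate hemispheres. Carleson's coefficient, in contrast, is defined through lengths. For a single measurable set $\Omega\subset\R^{n+1}$ we therefore consider
\[
v(x,r)=\left|\frac{|\Omega\cap B(x,r)|}{|B(x,r)|}-\frac12\right|,\qquad
G_\Omega=\Big\{x:\int_0^1v(x,r)^2\,\frac{dr}r<\infty\Big\}.
\]
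Clearly $G_\Omega\subset\partial\Omega$. By polar coordinates and Minkowski's inequality, with $\Omega_1=\Omega$,
\begin{equation}\label{e:weaker}
\int_0^\rho v(x,r)^2\frac{dr}r\leq\int_0^\rho\left|\frac{\HH^n(\Omega\cap S(x,r))}{\HH^n(S(x,r))}-\frac12\right|^2\frac{dr}r\lesssim\int_0^\rho\ve_n(x,r)^2\frac{dr}r.
\end{equation}
Thus $x\in G_\Omega$ is the weakest of all the conditions above. It does not force flatness. By symmetry, $v$ vanishes for every boundary point and every radius if $\Omega=\{x_1x_2>0\}$, if $\Omega$ is one side of a helicoid (see \cite{Ni}), or if $\Omega=\{x_1^2+x_2^2>x_3^2+x_4^2\}$. The existence of such examples is the obstacle to naive generalisations of $\ve$ pointed out in \cite{FTV1}. Our first result shows that harmonic measure is not affected by it.

\begin{theorem}\label{t:hm}
Let $n\geq1$ and let $\Omega\subset\R^{n+1}$ be any domain, with non-polar complement if $n=1$. Let $\omega$ be its harmonic measure. Then $\omega|_{G_\Omega}\ll\HH^n$, and $\omega|_{G_\Omega}$ is concentrated on countably many Lipschitz graphs.
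\end{theorem}

There is no assumption on the size, capacity or accessibility of the boundary. The absolute continuity theorems of \cite{Wu,BJ,DJ,AAM} assume some form of rectifiability, and the rectifiability theorem of \cite{AHM} assumes absolute continuity on a set of finite measure. Here both properties are conclusions.

\begin{corollary}\label{c:hm}
\begin{enumerate}[\upshape(a)]
\item If $\Omega$ is a two-sided corkscrew domain with Ahlfors $n$-regular boundary, then $\omega=\omega|_{G_\Omega}+\omega|_{\partial\Omega\setminus G_\Omega}$ is the Lebesgue decomposition of $\omega$ with respect to $\HH^n|_{\partial\Omega}$.
\item If $\Omega\subsetneq\R^2$ is simply connected, then $\int_0^1v(x,r)^2\frac{dr}r=\infty$ at $\omega$-almost every twist point.
\end{enumerate}
\end{corollary}

Indeed, in (a) we have $\HH^n(\partial\Omega\setminus G_\Omega)=0$ by \eqref{e:weaker} and the Carleson estimate for $\ve_n^2$ in \cite{CTV}. In (b), the restriction of $\omega$ to the twist points is singular with respect to $\HH^1$ \cite[Chapter VI]{GM}.

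The next theorem concerns Hausdorff measure. Its first part is Carleson's conjecture for the volume coefficient. By \eqref{e:weaker}, its second part contains the rectifiability theorem of \cite{FTV1}, but it asks for no rate of decay of $\ve_n$.

\begin{theorem}\label{t:nta}
Let $n\geq1$ and $\Omega\subset\R^{n+1}$.
\begin{enumerate}[\upshape(a)]
\item If $\Omega$ is a uniform domain, then $G_\Omega$ is $n$-rectifiable. If $\Omega$ is an NTA domain, then $G_\Omega$ and the set of tangent points of $\Omega$ agree up to an $\HH^n$-null set.
\item If $\Omega$ is merely measurable, and $\ve_n$ refers to the pair $\Omega,\Omega^c$, then the set of $x\in G_\Omega$ with $\lim_{r\to0}\int_r^{2r}\ve_n(x,t)\frac{dt}t=0$ is $n$-rectifiable.
\end{enumerate}
\end{theorem}

\begin{remark}
Some hypothesis on $\Omega$ is needed in (a). Let $K$ be any compact Lebesgue null set. Cut each Whitney cube of $K^c$ of side $\ell\leq1$ into cubes of side $\ell^2$, and put one half of each small cube in $\Omega$. Then $v(x,r)\lesssim r$ on $K$, so $K\subset G_\Omega$. If $K^c$ is connected, thin tubes make $\Omega$ a domain. Also, slit domains show that the converse of Theorem \ref{t:hm} fails in general. Finally, the exponent $2$ cannot be raised. A von Koch curve with angles comparable to $k^{-1/2}$ in generation $k$ is purely unrectifiable, and it bounds a quasidisc with $v(x,r)\lesssim|\log r|^{-1/2}$ on the boundary.
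\end{remark}

\subsection{A spectral coefficient}
A hemisphere has first eigenvalue $n$. Allen, Kriventsov and Neumayer \cite{AKN2} proposed a form of Carleson's conjecture based on the coefficient which, after truncation, reads
\[
\Lambda(x,r)=\min\{1,|\lambda_1(x,r)-n|+|\lambda_2(x,r)-n|\}.
\]
One has $\Lambda^2\lesssim a$, but the reverse inequality fails. Whether square summability of $\Lambda$ produces tangents was left open in \cite[Section 1.3]{FTV2}.

\begin{theorem}\label{t:akn}
Let $\Omega_1,\Omega_2\subset\R^{n+1}$ be disjoint open sets. Then $\{x:\int_0^1\Lambda(x,r)^2\frac{dr}r<\infty\}$ is $n$-rectifiable. If $n\geq2$ and $\Omega_1\cup\Omega_2$ satisfies the capacity density condition, then this set and the set of tangent points of the pair agree up to an $\HH^n$-null set.
\end{theorem}

\subsection{Arbitrary codimension}
The mechanism behind these theorems does not involve two sides. In its simplest form it reads as follows. We write $\sigma_{\min}$ for the least singular value of a matrix.

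\begin{theorem}\label{t:codim}
Let $n,m\geq1$ and let $f:\R^{n+m}\to\R^m$ be bounded and measurable. The set of points $x$ such that
\[
\int_0^1\Big|\fint_{B(x,r)}f\,\Big|^2\,\frac{dr}r<\infty
\quad\text{and}\quad
\liminf_{r\to0}\sigma_{\min}\Big(\fint_{B(x,r)}f(z)\otimes\frac{z-x}r\,dz\Big)>0
\]
is $n$-rectifiable.
\end{theorem}

For example, take $f=(\mathbf 1_{\Omega_i}-\frac1{m+1})_{i=1}^m$, where $\Omega_0,\dots,\Omega_m$ is a partition of space. The first condition is then a Carleson condition for the volumes of the $m+1$ phases. The second asks that their barycentres stay in general position. This provides a sufficient condition of the kind sought in \cite[Section 1.3]{CTV}, and its proof uses neither compactness nor analytic varieties.

\subsection{An open question}
We do not know whether $G_\Omega$ is rectifiable for every two-sided corkscrew open set. The difficulty comes from configurations like $\{x_1x_2>0\}$, in which the barycentre of $\Omega\cap B(x,r)$ can be $x$ itself.

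\subsection{Structure of the article and description of the proofs}
Section \ref{s:prelim} fixes notation. Section \ref{s:graph} contains the main estimate and the proof of Theorem \ref{t:codim}. Averages over concentric balls control the convolution of $f$ with any radial kernel, and we choose a kernel with compactly supported Fourier transform. At each scale our set then lies near the zeros of a band-limited function. The restriction of such a function to a plane is again band-limited. Hence, if the set is close to a plane, the restriction is small together with its derivatives, with a \emph{linear} bound. This makes the zero set flatter at the next scale and gives a recursion which can be summed in $\ell^2$. The idea is modelled on Bernstein's inverse theorems in approximation theory. The stopping time scheme around it is that of David and Semmes \cite{DS} and L\'eger \cite{Le}, which is also used in \cite{JTV,FTV1}. In those two papers smoothed volume coefficients already appear as an auxiliary tool, once flatness has been obtained from $\ve$ or $\ve_n$.

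Section \ref{s:blow} studies blow-ups and proves Theorem \ref{t:nta}. The use of Gaussian averages to place a blow-up inside an analytic set comes from \cite{JTV}. Section \ref{s:hm} proves Theorem \ref{t:hm}. There we show that, near almost any place where the construction of Section \ref{s:graph} stops, Brownian motion has a definite chance to leave $\Omega$ away from the set under study. Arguments of this type go back to \cite{HW,Wu}. Section \ref{s:akn} proves Theorem \ref{t:akn}.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic notation}
We work in $\R^d=\R^n\times\R^m$, write $x=(\pi x,x^\perp)$, and identify $\R^n$ with $\R^n\times\{0\}$. Open balls are denoted by $B(x,r)$ in $\R^d$ and by $\Delta(y,r)$ in $\R^n$. Outer Lebesgue measure is $|\cdot|$. Hausdorff content is $\HH^n_\infty(A)=\inf\sum_i(\diam A_i)^n$, the infimum being over countable covers of $A$. It is upper semicontinuous under Hausdorff convergence of compact sets. We put $\vp_r=r^{-d}\vp(\cdot/r)$.

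\subsection{Tangent points and types of domain}
A point $x$ is a \emph{tangent point} of the pair $\Omega_1,\Omega_2$ if there is a unit vector $\nu$ with this property: for each $c\in(0,1)$ and all small $r$, one component of $\{z\in B(x,r):|(z-x)\cdot\nu|>c|z-x|\}$ lies in $\Omega_1$ and the other in $\Omega_2$. For a single domain we use the pair $\Omega,\R^{n+1}\setminus\overline\Omega$.

An open set has \emph{corkscrews} if every ball of radius $r<\diam\partial\Omega$ centred on its boundary contains a ball of radius $cr$ lying in the set. A domain is \emph{uniform} if it has corkscrews and satisfies the Harnack chain condition of \cite{JK}. It is \emph{NTA} if, in addition, such balls can also be found in $\R^{n+1}\setminus\overline\Omega$. Let $\capp_s$ be the capacity associated with the kernel $|x|^{-s}$. An open set $U\subset\R^{n+1}$ satisfies the \emph{capacity density condition} (CDC) if $\capp_{n-1}(B(x,r)\setminus U)\gtrsim r^{n-1}$ for $x\in\partial U$ and $r<\diam U$. For $n=1$ one asks instead for logarithmic capacity $\gtrsim r$.

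We will use the following known facts.

\begin{theorem}[\cite{AKN1,FTV1,FTV2}]\label{t:known}
For disjoint open sets $\Omega_1,\Omega_2\subset\R^{n+1}$ one has $\ve_n^2+\Lambda^2\lesssim a$. If $\Omega_1\cup\Omega_2$ satisfies the CDC, then $\int_0^1a(x,r)\frac{dr}r<\infty$ at $\HH^n$-almost every tangent point.
\end{theorem}

\subsection{Rectifiability}
A set is \emph{$n$-rectifiable} if countably many Lipschitz graphs over $n$-planes cover it up to an $\HH^n$-null set. We do not require finite measure. Put $\UU(A)=\inf_R\HH^n_\infty(A\setminus R)$, where $R$ runs over countable unions of such graphs. This is countably subadditive, and $A$ is rectifiable exactly when $\UU(A)=0$.

\begin{lemma}\label{l:iter}
If $\UU(F\cap\bar B(x,r))\leq r^n/4$ for all $x\in F$ and $r\leq r_0$, then $F$ is $n$-rectifiable.
\end{lemma}

\begin{proof}
Let $M$ be the supremum of $r^{-n}\UU(F\cap\bar B(x,r))$ over these balls. Apart from countably many graphs, $F\cap\bar B(x,r)$ is covered by closed balls centred on $F$ with $\sum r_i^n\leq r^n/2$. Hence $M\leq M/2$, and $M=0$.
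\end{proof}

For $g:\R^n\to\R^m$ and $k\in\mathbb Z$ set
\[
\gamma_k(y)=\inf_{\ell\text{ affine}}2^k\fint_{\Delta(y,2^{-k})}|g-\ell|.
\]
If $g$ is Lipschitz and compactly supported, Dorronsoro's theorem \cite{Do} gives
\begin{equation}\label{e:dor}
\|\nabla g\|_2^2\approx\sum_{k\in\mathbb Z}\|\gamma_k\|_2^2.
\end{equation}

\subsection{Band-limited functions}
Let $\BB_k$ be the class of $\Phi:\R^d\to\R^m$ with $|\Phi|\leq1$ and $\operatorname{spt}\widehat\Phi\subset\bar B(0,2^k)$. By Bernstein's inequality, $|D^j\Phi|\lesssim_j2^{jk}$. Given $\kappa>0$ and a sequence $\Phi_k\in\BB_k$, we call $x$ \emph{regular at level $k$} if $\sigma_{\min}(D\Phi_k(x))\geq\kappa2^k$. In this case $\ker D\Phi_k(x)$ has dimension $n$, and Taylor's formula gives, for all $x'$,
\begin{equation}\label{e:taylor}
\dist\big(x',x+\ker D\Phi_k(x)\big)\lesssim_\kappa2^{-k}\big(|\Phi_k(x)|+|\Phi_k(x')|\big)+2^k|x-x'|^2.
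\end{equation}

\begin{lemma}\label{l:kernel}
If $|f|\leq1$, $\vp$ is a radial Schwartz function and $0<r\leq\rho$, then
\[
\sum_{k\geq0}|\vp_{2^{-k}r}*f(x)|^2\lesssim_\vp\int_0^\rho\Big|\fint_{B(x,t)}f\,\Big|^2\,\frac{dt}t+\frac r\rho.
\]
\end{lemma}

\begin{proof}
We have $\vp_s*f(x)=\int_0^\infty\big(\fint_{B(x,t)}f\big)K(t/s)\frac{dt}t$, where $K(u)=-|B(0,1)|\,u^{d+1}\vp'(u)$. Since $|K(u)|\lesssim\min(u,1/u)$, we have $\sum_{k\geq0}|K(2^kt/r)|\lesssim\min(1,r/t)$. Apply Cauchy--Schwarz and sum.
\end{proof}

\section{From square function estimates to Lipschitz graphs}\label{s:graph}

This section is devoted to the following proposition, on which all our theorems depend.

\begin{proposition}\label{p:main}
Let $\kappa>0$ and $0<\tau\leq1/100$. Let $q\geq q_0(d,\kappa,\tau)$ be an integer and put $\eta=2^{-q}$. Let $\Phi_k\in\BB_k$ for $k\geq-q$, and let $F\subset\bar B(0,1)$ be compact and non-empty. Suppose that every $x\in F$ is regular at the levels $-q\leq k<0$ and satisfies
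\[
|x^\perp|\leq\eta,\qquad\sum_{k\geq-q}|\Phi_k(x)|^2\leq\eta^4.
\]
Then there are a $2\tau$-Lipschitz map $g:\R^n\to\R^m$ with $|g|\leq\tau$ and a function $t:F\to\{0\}\cup\{2^{-k}:k\geq0\}$ such that
\begin{equation}\label{e:close}
|x^\perp-g(\pi x)|\leq\tau\,t(x)\qquad\text{for }x\in F.
\end{equation}
Moreover $\{t>0\}=\Deg\cup\Thin\cup\BA$, where:
\begin{enumerate}[\upshape(a)]
\item if $x\in\Deg$ and $t(x)=2^{-k}$, then $x$ is not regular at level $k$, and $F\cap B(x,t(x))$ lies within $C_\kappa\eta\,t(x)$ of an $n$-plane through $x$;
\item if $x\in\Thin$, then $F\cap B(x,t(x))$ lies within $\tau\,t(x)$ of an affine $(n-1)$-plane;
\item the set $Y_{\BA}=\bigcup_{x\in\BA}\Delta(\pi x,t(x))$ has measure at most $\tau$.
\end{enumerate}
\end{proposition}

We first record a consequence. In any one of the three classes, select points $x_i$ in order of decreasing $t(x_i)$ so that the discs $\Delta(\pi x_i,t(x_i)/10)$ form a maximal disjoint family. Each $x$ in the class has an $x_i$ with $t(x_i)\geq t(x)$ and $|\pi x-\pi x_i|\leq t(x_i)/5$. By \eqref{e:close},
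\begin{equation}\label{e:cover}
\text{the class is contained in }\bigcup_iB(x_i,t(x_i)),\qquad\sum_it(x_i)^n\leq C_d.
\end{equation}
For $\BA$ the sum is at most $C_d\tau$. For $\Thin$, each set $F\cap B(x_i,t(x_i))$ is covered by $C_d\tau^{1-n}$ balls of radius $\tau t(x_i)$. Therefore
\begin{equation}\label{e:content}
\HH^n_\infty(\Thin\cup\BA)\leq C_d\,\tau.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:codim}, assuming Proposition \ref{p:main}]
We may assume $|f|\leq1$, and consider only the points at which the lower limit exceeds a fixed $c>0$. For $\phi(z)=(1-|z|^2)_+$, the matrix in the statement is a constant multiple of $rD(\phi_r*f)(x)$. Approximate $\phi$ in $W^{1,1}$ by a radial Schwartz function $\vp$ with spectrum in some ball $B(0,N)$, and put $\Phi_k=\vp_{N2^{-k}}*f/\|\vp\|_1\in\BB_k$. For some $\kappa>0$, each of our points is regular at all large levels. By Lemma \ref{l:kernel} it also satisfies $\sum_{k\geq0}|\Phi_k(x)|^2<\infty$.

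Fix $\tau$ small, then $q$, and then $\epsilon\ll\eta$. Our points are covered by the closed sets
\[
F_l=\Big\{x:\ x\text{ is regular at all levels }k\geq l,\ \ \sum_{k\geq l}|\Phi_k(x)|^2\leq\epsilon^4\Big\},\qquad l\geq0.
\]
Let $x\in F_l$ and let $r$ be a small dyadic number. By \eqref{e:taylor} with $2^kr\approx\epsilon$, the set $F_l\cap\bar B(x,r)$ lies within $C_\kappa\epsilon r\leq\eta r$ of an $n$-plane through $x$. After a similarity, Proposition \ref{p:main} applies to it, with $\Deg=\varnothing$. Points with $t=0$ lie on the graph of $g$, so \eqref{e:content} gives $\UU(F_l\cap\bar B(x,r))\leq C_d\tau r^n$. Lemma \ref{l:iter} concludes the proof.
\end{proof}

We turn to the proof of the proposition. In the rest of this section, implicit constants may depend on $d,\kappa,\tau$, but not on $q$.

\subsection{The approximating Lipschitz graph}
If $k\geq0$ and $x\in F$ is regular at level $k-q$, put $V_k(x)=x+\ker D\Phi_{k-q}(x)$. By \eqref{e:taylor},
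\begin{equation}\label{e:flat}
\dist(x',V_k(x))\lesssim\eta2^{-k}\qquad\text{for }x'\in F\cap B(x,200\cdot2^{-k}).
\end{equation}
Set $E_{-1}=F$. For $k\geq0$ let $E_k$ consist of those $x\in E_{k-1}$ such that
\begin{enumerate}[(i)]
\item $x$ is regular at level $k$;
\item $F\cap B(x,2^{-k})$ does not lie within $\tau2^{-k}$ of any affine $(n-1)$-plane;
\item $V_k(x)$ is the graph of an affine map $\R^n\to\R^m$ of slope at most $\tau$.
\end{enumerate}
Note that $V_k(x)$ is defined for all $x\in E_{k-1}$. Whenever it is a graph, we call the affine map $\ell_{k,x}$. Put $t=2^{-k}$ on $E_{k-1}\setminus E_k$ and $t=0$ on $\bigcap_kE_k$. Assign each $x\in E_{k-1}\setminus E_k$ to $\Deg$, $\Thin$ or $\BA$ according to the first of (i), (ii), (iii) which fails. Properties (a) and (b) are then clear.

If $k\geq0$, $x\in E_k$ and $x'\in F$, then
\begin{equation}\label{e:cone}
|x-x'|\leq\max\{2^{-k},2|\pi x-\pi x'|\}.
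\end{equation}
Indeed, if $|x-x'|>2^{-k}$, choose $0\leq j\leq k$ with $2^{-j}<|x-x'|\leq2^{1-j}$, and use \eqref{e:flat} and (iii) at level $j$.

Now let $x,x'\in E_k$ with $|\pi x-\pi x'|\leq30\cdot2^{-k}$, and let $j\in\{k,k+1\}$. By (ii), $F\cap B(x,2^{-k})$ contains $n+1$ points, each at distance at least $\tau2^{-k}$ from the affine span of the preceding ones. By \eqref{e:flat} and \eqref{e:cone}, they all lie within $C\eta2^{-k}$ of both $V_k(x)$ and $V_j(x')$. Hence $V_j(x')$ is a graph, and
\begin{equation}\label{e:coh}
|\ell_{j,x'}-\ell_{k,x}|\lesssim\eta2^{-k}\qquad\text{on }\Delta(\pi x,50\cdot2^{-k}).
\end{equation}
Comparing with $\R^n$ in the same way, we find $|\ell_{0,x}|\lesssim\eta$ on $\Delta(0,50)$ whenever (ii) holds at level $0$.

For $k\geq0$ choose $x_{k,i}\in E_k$ whose projections form a maximal $2^{-k}$-separated subset of $\pi E_k$. Take smooth functions $\phi_{k,i}\geq0$, supported in $\Delta(\pi x_{k,i},10\cdot2^{-k})$, with $|D^j\phi_{k,i}|\lesssim2^{jk}$ for $j\leq2$, whose sum over $i$ equals $1$ within distance $8\cdot2^{-k}$ of $\pi E_k$. Define
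\[
g_{-1}=0,\qquad b_k=\sum_i\phi_{k,i}\,(\ell_{k,x_{k,i}}-g_{k-1}),\qquad g_k=g_{k-1}+b_k.
\]
Within distance $8\cdot2^{-k}$ of $\pi E_k$ we have $g_k=\sum_i\phi_{k,i}\ell_{k,x_{k,i}}$. So \eqref{e:coh} gives
\begin{equation}\label{e:gk}
|D^j(g_k-\ell_{k,x})|\lesssim\eta2^{(j-1)k}\quad\text{on }\Delta(\pi x,8\cdot2^{-k}),\qquad x\in E_k,\ j\leq2.
\end{equation}
For $k\geq1$, apply \eqref{e:coh} and \eqref{e:gk} at level $k-1$ to the points $x_{k,i}$. For $k=0$, use the bound on $\ell_{0,x}$. We obtain
\begin{equation}\label{e:bk}
|D^jb_k|\lesssim\eta2^{(j-1)k},\qquad j\leq2.
\end{equation}
Thus $g=\sum_kb_k$ is supported in $\Delta(0,12)$, and $|g-g_k|\lesssim\eta2^{-k}$ for $k\geq-1$.

Given $y$ and $k$, let $j\leq k$ be the largest index with $y\in\operatorname{spt}b_j$, if there is one. Then $\nabla g_k(y)=\nabla g_{j-1}(y)+\nabla b_j(y)$, which has norm at most $\tau+C\eta$ by \eqref{e:gk} and \eqref{e:bk}. Hence $g$ is $2\tau$-Lipschitz. Since $\ell_{k,x}(\pi x)=x^\perp$, \eqref{e:gk} gives $|x^\perp-g(\pi x)|\lesssim\eta2^{-k}$ for $x\in E_k$. This is also true for $k=-1$, and \eqref{e:close} follows.

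Let $U_k=\{y:\dist(y,\pi E_k)<11\cdot2^{-k}\}$ for $k\geq0$. These sets decrease. Let $K(y)\leq\infty$ be the supremum of the indices with $y\in U_k$, with $K(y)=-1$ off $U_0$. By \eqref{e:bk} we have $|D^2g_k|\lesssim\eta2^k$. If $k>K(y)$, then $g=g_{K(y)}$ on $\Delta(y,2^{-k})$. Consequently, for $k\geq0$,
\begin{equation}\label{e:apriori}
\gamma_k(y)\leq\inf_{\ell\text{ affine}}2^k\sup_{\Delta(y,2^{-k})}|g-\ell|\lesssim\eta\min\{1,2^{K(y)-k}\}.
\end{equation}

Finally, let $x\in\BA$ and $t(x)=2^{-k}$. Then $k\geq1$, and $\ell_{k-1,x}$ has slope at least $\tau/2$ by \eqref{e:coh}. Since $|g-\ell_{k-1,x}|\lesssim\eta t(x)$ on $\Delta(\pi x,t(x))$, Poincar\'e's inequality shows that the mean of $|\nabla g|$ on this disc is $\gtrsim1$. The maximal theorem gives $|Y_\BA|\lesssim\|\nabla g\|_2^2$. Property (c) therefore follows, for large $q$, from the next lemma.

\subsection{The main estimate}

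\begin{lemma}\label{l:energy}
We have $\|\nabla g\|_2^2\lesssim\eta$.
\end{lemma}

Put $\Gamma(u)=(u,g(u))$ and $\delta(u)=\dist(\Gamma(u),F)$. Choose a point $x_u\in F$ nearest to $\Gamma(u)$, measurably in $u$, and set
\[
e_k(u)=|\Phi_k(x_u)|,\qquad h_k(u)=\min\{1,2^k\delta(u)\},\qquad P_k(u)=\frac{2^{kn}}{(1+2^k|u|)^{2n+3}}.
\]
Then $\sum_{k\geq0}e_k^2\leq\eta^4$ everywhere, and $|\Phi_k\circ\Gamma|\lesssim e_k+h_k$.

\begin{claim}\label{c:decay}
There is an integer $p\geq1$, independent of $q$, such that for $k\geq0$ and $y\in U_{k+q}$,
\begin{equation}\label{e:decay}
\gamma_{k+p}(y)\leq\frac14\sum_{i\geq0}2^{-i}\gamma_{k-i}(y)+C\,P_k*e_k(y)+C\,P_k*h_k(y).
\end{equation}
\end{claim}

\begin{proof}[Proof of Lemma \ref{l:energy}, assuming the claim]
Let $\Sigma^2=\sum_{j\in\mathbb Z}\|\gamma_j\|_2^2$, which is finite by \eqref{e:dor}. Consider first the pairs $(j,y)$ for which the claim does not estimate $\gamma_j(y)$. For $j<p$ we have $\|\gamma_j\|_2\leq2^j\|g\|_2\lesssim2^j\eta$. If $j\geq p$ and $y\notin U_{j-p+q}$, then $j>K(y)-q$. By \eqref{e:apriori} and the support of $g$, all these pairs contribute at most $Cq\eta^2$ to $\Sigma^2$.

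Since $\gamma_{k+p}\lesssim\eta$, the last term of \eqref{e:decay} may be replaced by $C\min\{\eta,P_k*h_k\}$, and hence by $C(\eta P_k*h_k)^{1/2}$. Minkowski's inequality now gives
\begin{equation}\label{e:sigma}
\Sigma\leq\frac12\Sigma+Cq^{1/2}\eta+C\Big(\sum_{k\geq0}\int_{U_0}(P_k*e_k)^2\Big)^{1/2}+C\Big(\eta\sum_{k\geq0}\int_{U_{k+q}}P_k*h_k\Big)^{1/2}.
\end{equation}
We have $P_k*\mathbf 1_{U_0}(u)\lesssim(1+|u|)^{-n-1}$ uniformly in $k\geq0$. By Cauchy--Schwarz and Fubini, the first sum is therefore $\lesssim\eta^4$.

For the second sum, note that $\delta$ is $2$-Lipschitz and that $\delta\leq2^{-k}$ on $U_{k+q}$. Hence $P_k*\mathbf 1_{U_{k+q}}\lesssim(1+2^k\delta)^{-n-3}$, and
\[
\sum_{k\geq0}\int_{U_{k+q}}P_k*h_k\lesssim\int_{\R^n}\sum_{k\geq0}\frac{\min\{1,2^k\delta\}}{(1+2^k\delta)^{n+3}}\lesssim\int_{\R^n}(1+\delta)^{-n-3}\lesssim1,
\]
because $\delta(u)\geq|u|-1$. Thus \eqref{e:sigma} yields $\Sigma^2\lesssim\eta$, and we conclude by \eqref{e:dor}.
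\end{proof}

\begin{proof}[Proof of Claim \ref{c:decay}]
Translate and dilate so that $y=0$ and $k=0$, and write $\Phi=\Phi_0$. There is a point $x\in E_q$ with $|x-\Gamma(0)|\lesssim\eta$. It is regular at level $0$, and $x+\ker D\Phi(x)=V_q(x)$ has slope at most $\tau$. So the $m\times m$ matrix $D_\perp\Phi(x)$ of derivatives in the last $m$ variables has $\sigma_{\min}\geq\kappa/2$. By Bernstein's inequality, $\sigma_{\min}(D_\perp\Phi)\geq\kappa/4$ on $B(x,4c)$, for some $c=c(d,\kappa)\in(0,1)$.

Let $\ell$ be a minimiser for $\gamma_0(0)$. By \eqref{e:apriori}, $|g-\ell|\lesssim\eta$ on $\Delta(0,1)$. In particular $\ell$ has slope at most $1$. Put
\[
\Psi(u)=\Phi(u,\ell(u)),\qquad M(u)=D_\perp\Phi(u,\ell(u)),
\]
\[
\beta=\sum_{i\geq0}2^{-i}\gamma_{-i}(0),\qquad\mathcal E=\int P_0\,|\Phi\circ\Gamma|.
\]
Comparing minimisers at consecutive scales, we get $\fint_{\Delta(0,2^j)}|g-\ell|\lesssim2^j\sum_{i=0}^j\gamma_{-i}(0)$ for $j\geq0$. Since $|\Psi|\leq|\Phi\circ\Gamma|+C|g-\ell|$, it follows that $\int P_0|\Psi|\lesssim\beta+\mathcal E$.

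By the Paley--Wiener theorem, $\Phi$ is a bounded function of exponential type. So is $\Psi$, with type at most $C_d$. Therefore $\Psi=\Psi*\zeta$ for a fixed Schwartz function $\zeta$ on $\R^n$, and
\[
\|\Psi\|_{C^2(\Delta(0,1))}\lesssim\int P_0|\Psi|\lesssim\beta+\mathcal E.
\]
On $\Delta(0,c)$ the matrix $M$ is invertible and $\|M^{-1}\|_{C^2}\lesssim1$. Thus $\|M^{-1}\Psi\|_{C^2(\Delta(0,c))}\lesssim\beta+\mathcal E$ as well.

Taylor's formula in the last $m$ variables gives $\Phi\circ\Gamma=\Psi+M(g-\ell)+O(|g-\ell|^2)$. Hence
\[
|g-\ell+M^{-1}\Psi|\lesssim|\Phi\circ\Gamma|+\eta|g-\ell|\qquad\text{on }\Delta(0,c).
\]
For $2^{-p}\leq c$, approximate $g$ on $\Delta(0,2^{-p})$ by the first order Taylor polynomial of $\ell-M^{-1}\Psi$. This gives
\[
\gamma_p(0)\leq C2^{-p}(\beta+\mathcal E)+C2^{p(n+1)}(\mathcal E+\eta\beta).
\]
Choose $p$ with $C2^{-p}\leq1/8$, and then $q_0$ so that $C2^{p(n+1)}\eta\leq1/8$. As $\mathcal E\lesssim P_0*(e_0+h_0)(0)$, the claim follows. This completes the proof of Proposition \ref{p:main}.
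\end{proof}

\section{Blow-ups and rectifiability}\label{s:blow}

From now on $m=1$. Put $f=2\cdot\mathbf 1_\Omega-1$, so that $|\fint_{B(x,r)}f|=2v(x,r)$, and let $\chi(z)=\sign z^\perp$. Fix $\vp=\psi^2$ with $\int\vp=1$, where $\psi$ is a real radial Schwartz function with spectrum in $B(0,1/2)$. We take
\[
\Phi_k=\vp_{2^{-k}}*f\in\BB_k,\qquad\kappa=\int_{\R^n}\vp(y,0)\,dy.
\]
The function $\vp*\chi$ vanishes exactly on $\R^n$, and its gradient has norm $2\kappa$ there.

\subsection{Blow-ups}
For $\epsilon,\rho\in(0,1)$ consider the closed set
\[
G(\epsilon,\rho)=\Big\{x:\int_0^\rho v(x,r)^2\frac{dr}r\leq\epsilon\Big\}.
\]
When proving Theorem \ref{t:nta}(b), we add the closed condition that $\int_r^{2r}\ve_n(x,t)\frac{dt}t\leq\epsilon$ for all $r\leq\rho$.

Let $\epsilon_j\to0$ and $r_j/\rho_j\to0$. For each $j$ take a closed subset of $G(\epsilon_j,\rho_j)$ and a point $x_j$ in it. Apply a similarity which sends $B(x_j,r_j)$ to $B(0,1)$, and denote by $F_j,\Omega_j,f_j$ the images of the subset, of $\Omega$ and of $f$. Along a subsequence, $f_j\to f_\infty$ weak-$*$ in $L^\infty$, and $F_j\to F_\infty$ locally in the Hausdorff sense. We call $(f_\infty,F_\infty)$ a \emph{blow-up}. By Fatou's lemma,
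\begin{equation}\label{e:zero}
\int_{B(x,r)}f_\infty=0\qquad\text{for all }x\in F_\infty,\ r>0.
\end{equation}

\begin{lemma}\label{l:blow}
Let $(f_\infty,F_\infty)$ be a blow-up.
\begin{enumerate}[\upshape(a)]
\item If $f_\infty\neq0$, then $F_\infty$ lies in the zero set of a non-zero real analytic function.
\item If $\HH^n(F_\infty\cap\R^n)>0$, then $f_\infty$ is odd in $z^\perp$.
\item If $f_\infty=\pm\chi$, then $F_\infty\subset\R^n$. Moreover, for every $q$ and all large $j$, the set $F_j\cap\bar B(0,1)$ and the functions $\vp_{2^{-k}}*f_j$ satisfy the hypotheses of Proposition \ref{p:main}, and the origin is regular at level $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The heat extension of $f_\infty$ is real analytic in space. By \eqref{e:zero} it vanishes on $F_\infty$ at all times. This gives (a).

In case (b) it vanishes on all of $\R^n$. Its even part then has zero Cauchy data on $\R^n\times(0,\infty)$. By the heat equation, all its normal derivatives vanish there. So the even part is zero.

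For (c), note that $\vp_{2^{-k}}*f_j\to\pm\vp_{2^{-k}}*\chi$ in $C^1_{\rm loc}$ for each $k$. By Lemma \ref{l:kernel}, $\sum_{k\geq-q}|\vp_{2^{-k}}*f_j|^2\to0$ uniformly on $F_j$. All the assertions follow from these two facts.
\end{proof}

\begin{lemma}\label{l:rigid}
In either case of Theorem \ref{t:nta}, let $(f_\infty,F_\infty)$ be a blow-up with $\HH^n(F_\infty)>0$. Then $f_\infty\neq0$. If $\HH^n(F_\infty\cap\R^n)>0$, then $f_\infty=\pm\chi$.
\end{lemma}

\begin{proof}
Suppose first that $\Omega$ is uniform. We may assume that the closed sets $\Omega_j^c$ converge. Let $\Omega_\infty$ be the complement of their limit, so that $f_\infty=1$ on $\Omega_\infty$. By the corkscrew condition, every limit of points of $\Omega_j$ belongs to $\overline{\Omega_\infty}$. Hence $\Omega_\infty\neq\varnothing$, and $f_\infty=-1$ outside $\overline{\Omega_\infty}$. By the Harnack chain condition, $\Omega_\infty$ is connected. If $f_\infty$ is odd, then $\Omega_\infty$ misses $\R^n$, and so it lies on one side of $\R^n$. Then $f_\infty=-1$ on the other side, and $f_\infty=\pm\chi$.

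Consider now case (b). Take distinct points $x,x'\in F_\infty$, which are limits of $y_j,y_j'\in F_j$. Observe that $2\ve_n(y,t)$ is the distance in $L^1(\bS^n)$ from $f(y+t\,\cdot)$ to the compact family of functions $\theta\mapsto\sign(\nu\cdot\theta)$, $\nu\in\bS^n$. Therefore, composing $f_j$ with a rotation $O$ about $y_j$ or about $y_j'$ changes it in $L^1(B(0,M))$ by at most $C_M|O-I|+o(1)$, uniformly in $O$.

The rotation $O^{-1}$ about $y'_j$, followed by the rotation $O$ about $y_j$, is the translation by $(O-I)e$, where $e=y_j'-y_j$. Every small vector $u$ is a sum of three vectors $\pm(O-I)e$ with $|O-I|\lesssim|u|^{1/2}$. Indeed, one of them matches the component of $u$ orthogonal to $e$, and a pair of opposite rotations corrects the component along $e$. It follows that
\[
\limsup_{j\to\infty}\ \sup_{|u|\leq s}\|f_j(\cdot+u)-f_j\|_{L^1(B(0,M))}\lesssim s^{1/2}
\]
for small $s$, with a constant depending on $M,x,x'$. By the Kolmogorov--Riesz theorem, $f_j\to f_\infty$ in $L^1_{\rm loc}$. Hence $|f_\infty|=1$. Moreover, on almost every sphere centred at $x$ or $x'$, the set $\{f_\infty=1\}$ is a hemisphere.

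If $\HH^n(F_\infty\cap\R^n)>0$, choose $x,x'\in\R^n$. Since $f_\infty$ is odd, each of these hemispheres is the upper or the lower one. Thus $\chi f_\infty$ is radial about both $x$ and $x'$. By the previous paragraph it is invariant under translations, so it is constant.
\end{proof}

\subsection{Proof of Theorem \ref{t:nta}}
We begin with balls in which the set is flat.

\begin{lemma}\label{l:flatball}
In either case of Theorem \ref{t:nta}, for each $\theta>0$ there is $\sigma>0$ with the following property. Let $F=G(\epsilon,\rho)$, $x\in F$, $\epsilon\leq\sigma$ and $r\leq\sigma\rho$. If $F\cap\bar B(x,r)$ lies within $\sigma r$ of a hyperplane, then $\UU(F\cap\bar B(x,r))\leq\theta r^n$.
\end{lemma}

\begin{proof}
Otherwise there is a blow-up sequence with $F_j\subset\bar B(0,1)$, $F_\infty\subset\R^n$ and $\UU(F_j)>\theta$. Then $\HH^n_\infty(F_\infty)\geq\theta$, and $f_\infty=\pm\chi$ by Lemma \ref{l:rigid}. Fix a small $\tau$. By Lemma \ref{l:blow}(c), Proposition \ref{p:main} applies to $F_j$ with some $q=q_j\to\infty$.

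We claim that, for large $j$, every $x\in\Deg$ satisfies
\[
\HH^n_\infty(F_j\cap B(x,t(x)))\leq\tau\,t(x)^n.
\]
If not, blow up along balls $B(x,t(x))$ for which this fails. By Proposition \ref{p:main}(a), after rotations the new limit set meets $\R^n$ in positive measure. The new limit function is then $\pm\chi$. By Lemma \ref{l:blow}(c), $x$ is eventually regular at the level $k$ with $2^{-k}=t(x)$. This contradicts $x\in\Deg$.

The claim, \eqref{e:cover} and \eqref{e:content} give $\UU(F_j)\leq C_n\tau$, which is absurd if $\tau$ is small.
\end{proof}

Next we show that there is $\epsilon>0$ such that
\begin{equation}\label{e:quarter}
\UU(G(\epsilon,\rho)\cap\bar B(x,r))\leq r^n/4\qquad\text{for all }\rho,\ x\in G(\epsilon,\rho),\ r\leq\epsilon\rho.
\end{equation}
If not, there is a blow-up sequence with $F_j\subset\bar B(0,1)$ and $\UU(F_j)>1/4$. By Lemmas \ref{l:rigid} and \ref{l:blow}(a), $F_\infty$ lies in the zero set $Z$ of a non-zero real analytic function. Such a set has locally finite $\HH^n$-measure, and it is a smooth hypersurface near $\HH^n$-almost all of its points \cite[3.4.8--3.4.10]{Fe}.

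Put $M=\HH^n(Z\cap B(0,2))$. Take $\theta$ small and $\sigma$ as in Lemma \ref{l:flatball}. By Vitali's theorem, almost all of $F_\infty$ is covered by open balls $B_i$, centred on $F_\infty$ and with radii $s_i$, such that $\sum s_i^n\leq C_nM$ and $Z\cap4B_i$ lies within $\sigma s_i$ of a hyperplane. Cover the rest of $F_\infty$ by an open set of content at most $1/8$. This set and finitely many of the $B_i$ cover $F_\infty$, and hence also $F_j$ for large $j$. Lemma \ref{l:flatball} applies to a ball of radius $2s_i$ which contains $B_i$ and is centred on $F_j$; for this, note that the rescalings of the whole set $G(\epsilon_j,\rho_j)$ accumulate only on $Z$. So $\UU(F_j)\leq1/8+C_nM\theta$, which is a contradiction.

By \eqref{e:quarter} and Lemma \ref{l:iter}, each set $G(\epsilon,1/l)$ is rectifiable. These sets cover the sets in Theorem \ref{t:nta}, so the rectifiability assertions are proved.

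By Egorov's theorem, almost all of either set is covered by compact subsets $F$ of $C^1$ hypersurfaces with this property: for each $\epsilon$ there is $\rho$ such that $F\subset G(\epsilon,\rho)$. Let $x$ be a density point of $F$ in its hypersurface, and choose coordinates in which the tangent plane is $\R^n$. Every blow-up of $F$ at $x$ equals $\R^n$. By Lemma \ref{l:rigid},
\begin{equation}\label{e:L1}
\text{every weak-$*$ limit of $f(x+r\,\cdot)$ as $r\to0$ is $\pm\chi$.}
\end{equation}
Since $|f|=|\chi|=1$, the convergence holds in $L^1_{\rm loc}$.

Suppose now that $\Omega$ is NTA. If boundary points tended to $x$ inside a cone $\{|(z-x)^\perp|>c|z-x|\}$, their interior and exterior corkscrew balls would contradict \eqref{e:L1}. So each such cone misses $\partial\Omega$ near $x$, and by \eqref{e:L1} its two halves lie on opposite sides. Thus $x$ is a tangent point. Conversely, almost every tangent point belongs to $G_\Omega$, by Theorem \ref{t:known} and \eqref{e:weaker}. \qed

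\section{Harmonic measure in arbitrary domains}\label{s:hm}

We prove Theorem \ref{t:hm}. By Egorov's theorem, any Borel subset of $G_\Omega$ with positive harmonic measure contains a set $F$ as in the next proposition. The theorem follows from it by exhaustion.

\begin{proposition}\label{p:hm}
Let $F\subset\partial\Omega$ be compact, with $\omega(F)>0$. Suppose that $\int_0^\rho v(x,r)^2\frac{dr}r\to0$ uniformly on $F$ as $\rho\to0$. Then $F$ contains a compact subset $Z$ of a Lipschitz graph such that $\HH^n(Z)>0$ and $\omega(Z)>0$.
\end{proposition}

\subsection{The initial ball}
Let $w(z)$ be the probability that Brownian motion started at $z$ does not make its first visit to $\Omega^c$, at positive times, in $F$. Then $0\leq w\leq1$, and $w$ is superharmonic in $\R^{n+1}\setminus F$. We have $w(z)=1-\omega^z(F)$ in $\Omega$, and $w=1$ almost everywhere in $\Omega^c\setminus F$.

By martingale convergence, $w$ tends to $0$ along almost every path which exits through $F$. So there are $z_j\in\Omega$ with $w(z_j)\to0$ and $d_j=\dist(z_j,F)\to0$. Let $x_j\in F$ be nearest to $z_j$. Choose $r_j$ with $r_j/d_j\to0$ so slowly that $w(z_j)(d_j/r_j)^{n+1}\to0$. Blow up along $B(x_j,r_j)$, with $z_j-x_j$ pointing upwards, and denote by $w_j$ the image of $w$. Since the mean of $w$ over $B(z_j,d_j)$ is at most $w(z_j)$,
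\begin{equation}\label{e:wsmall}
w_j\to0\quad\text{in }L^1_{\rm loc}(\{z^\perp>0\}).
\end{equation}
Hence $f_\infty=1$ in the upper half-space. By \eqref{e:zero} at the origin, $f_\infty=\chi$.

We will fix a large constant $A=A(n)$, then $\tau\ll A^{-2}$, and finally take $j$ large. From now on we work in the rescaled picture and omit the index $j$. By Lemma \ref{l:blow}(c), Proposition \ref{p:main} applies to $F'=F\cap\bar B(0,1)$, and
\begin{equation}\label{e:topflat}
|x^\perp|\leq\tau\qquad\text{for }x\in F\cap B(0,3A).
\end{equation}
Let $g$ and $t$ be given by the proposition, and put $\Gamma(y)=(y,g(y))$. Define
\begin{gather*}
S(y)=\sup_{x\in F'}\big(t(x)-2|\pi x-y|\big)_+,\\
T(y)=\max\big(\{0\}\cup\{t(x):x\in F',\ 2|\pi x-y|\leq t(x)\}\big),\\
R(y)=\max\{T(y),\dist(y,\pi F')\}.
\end{gather*}
The function $S$ is $2$-Lipschitz, and $S\leq T\leq R$. Also $t(x)\leq S(\pi x)$ on $F'$. By \eqref{e:close} and \eqref{e:topflat}, the Lipschitz domain
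\[
D=\{z:|\pi z|<1/2,\ \ g(\pi z)+\tau S(\pi z)<z^\perp<3\}
\]
does not meet $F$. Let $Z=F\cap\partial D\cap\Gamma(\R^n)$. If $y\in\Delta(0,1/10)$ and $R(y)=0$, then $\Gamma(y)\in Z$. Our task is to show that
\[
Y=\{y\in\Delta(0,1/10)\setminus Y_\BA:R(y)>0\}
\]
is small. For $y\in Y$ we have $R(y)\leq1$. Let $W_y$ be the closed ball with centre $(y,g(y)+R(y))$ and radius $R(y)/10$. Then $2W_y\subset D$.

\subsection{Escaping near the stopping region}

\begin{lemma}\label{l:escape}
There is $c=c(n)>0$ such that $w\geq c$ on $W_y$ for all $y\in Y$.
\end{lemma}

\begin{proof}
Write $R=R(y)$. We first check that
\begin{equation}\label{e:slab}
|x^\perp-g(y)|\leq R/(2A)\qquad\text{for }x\in F\cap B(\Gamma(y),2AR).
\end{equation}
If $x\in F'$, this follows from \eqref{e:close}, because $t(x)\leq R+2|\pi x-y|$. If $x\notin F'$, then $R\geq1/(4A)$, and it follows from \eqref{e:topflat}. Consider the regions
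\[
O^\pm=\{z\in B(\Gamma(y),AR):\pm(z^\perp-g(y))>R/A\}.
\]
They are at distance at least $R/(2A)$ from $F$, and $W_y\subset O^+$. Recall that $w=1$ almost everywhere on $O^\pm\setminus\Omega$. By the super-mean value inequality along chains of balls avoiding $F$, it suffices to prove one of the following statements:
\begin{enumerate}[(I)]
\item $|O^+\setminus\Omega|\gtrsim R^{n+1}$;
\item $|(O^+\cup O^-)\setminus\Omega|\gtrsim R^{n+1}$, and $F$ misses a ball $B(z,R/16)$ with $|z-\Gamma(y)|\leq R$ and $|z^\perp-g(y)|\leq R/A$.
\end{enumerate}
In (II), the ball provides a passage from $O^-$ to $O^+$.

The first half of (II) always holds. Indeed, there is $x\in F'$ with $|x-\Gamma(y)|\leq2R$. Take $k\geq0$ with $R\leq2^{-k}<2R$. As $|\Phi_k(x)|\leq\eta^2$, the probability measure $\vp_{2^{-k}}(z-x)\,dz$ gives mass at least $1/4$ to $\Omega^c$. It gives mass $O(1/A)$ to the complement of $O^+\cup O^-$.

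If $R=\dist(y,\pi F')$, then $R\leq1/10$, since $0\in F'$. So $F$ misses $B(\Gamma(y),R)$, and (II) holds. Otherwise there is $x\in F'$ with $t(x)=R$ and $|\pi x-y|\leq R/2$. Since $y\notin Y_\BA$, we have $x\in\Thin\cup\Deg$.

If $x\in\Thin$, choose a unit vector $e\in\R^n$ orthogonal to the $(n-1)$-plane of Proposition \ref{p:main}(b). The ball $B(x+Re/8,R/16)$ lies in $B(0,1)\cap B(x,R)$, and so it misses $F$. Again (II) holds.

If $x\in\Deg$, normalise so that $x=0$ and $R=1$. Then $|\nabla(\vp*f)(0)|<\kappa$, while $|\nabla(\vp*\chi)(0)|=2\kappa$. Since $|\nabla\vp|=2\vp^{1/2}|\nabla\psi|$, Cauchy--Schwarz gives
\[
\kappa^2\leq\Big(\int|\nabla\vp|\,|f-\chi|\Big)^2\lesssim\int\vp\,|f-\chi|=4\int_{\{z^\perp>0\}\setminus\Omega}\vp+\vp*f(0).
\]
The last term is at most $\eta^2$. The part of $\{z^\perp>0\}$ outside $O^+$ has $\vp$-mass $O(1/A)$. Hence (I) holds.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:hm}}
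Let $\omega_D$ and $\mathcal G_D$ be the harmonic measure and the Green function of $D$. The Lipschitz character of $D$ is bounded independently of $j$. By \eqref{e:wsmall}, we can choose a pole $z_*\in\Omega$, within distance $1/10$ of $(0,2)$, with $w(z_*)\to0$ as $j\to\infty$. By Dahlberg's theorem \cite{Da}, $\omega_D^{z_*}$ and $\HH^n|_{\partial D}$ are $A_\infty$-equivalent, uniformly in $j$.

Choose finitely many $y_i\in Y$, with $R_i=R(y_i)$, such that the discs $\Delta(y_i,R_i/10)$ are disjoint and $\sum R_i^n\gtrsim|Y|$. Let $\Delta_i$ be the part of the bottom of $D$ which projects onto the $i$-th disc. Let $\xi_i$ be the centre of $W_{y_i}$. The standard estimates of \cite[Section 4]{JK} give
\[
\omega_D^z(\Delta_i)\gtrsim1\quad\text{for }z\in W_{y_i},\qquad\omega_D^{z_*}(\Delta_i)\approx R_i^{n-1}\mathcal G_D(z_*,\xi_i).
\]
Let $p_i$ be equal to $1$ on $W_{y_i}$, equal to $0$ on $\partial D$, and harmonic in between. By the maximum principle, $p_i(z)\lesssim\omega_D^z(\Delta_i)$ in $D$, and $p_i(z_*)\gtrsim R_i^{n-1}\mathcal G_D(z_*,\xi_i)$. Since the $\Delta_i$ are disjoint, $\sum_ip_i\lesssim1$. As $w$ is superharmonic in $D$, Lemma \ref{l:escape} and the maximum principle imply $\sum_ip_i\lesssim w$. Therefore
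\[
\omega_D^{z_*}\Big(\bigcup_i\Delta_i\Big)\lesssim\sum_ip_i(z_*)\lesssim w(z_*).
\]
By Dahlberg's theorem, $|Y|\to0$ as $j\to\infty$. Since $|Y_\BA|\leq\tau$, we conclude that $\HH^n(Z)\gtrsim1$, and so $\omega_D^{z_*}(Z)\gtrsim1$.

A path from $z_*$ which leaves $D$ through $Z$ either leaves $\Omega$ at the same point, or has left $\Omega$ earlier at a point of $D$. The second event has probability at most $w(z_*)$, because $D\cap F=\varnothing$. Hence
\[
\omega^{z_*}(Z)\geq\omega_D^{z_*}(Z)-w(z_*)>0
\]
for large $j$. As $\Omega$ is connected, $\omega(Z)>0$ for every pole. \qed

\section{The eigenvalue coefficient}\label{s:akn}

We prove Theorem \ref{t:akn}. Among open subsets of $\bS^n$ of given area, caps minimise the first eigenvalue \cite{Sp,FH}. The eigenvalue of a cap decreases with its area, and the derivative is non-zero at the hemisphere. So each $\Omega_i$ occupies at least a proportion $\frac12-C\Lambda(x,r)$ of $S(x,r)$. The two sets are disjoint, and $\ve_n^2\lesssim a\lesssim\Lambda$ by Theorem \ref{t:known} and the definition of $a$. Hence
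\[
\left|\frac{\HH^n(\Omega_1\cap S(x,r))}{\HH^n(S(x,r))}-\frac12\right|\lesssim\Lambda(x,r),\qquad\ve_n(x,r)\lesssim\Lambda(x,r)^{1/2}.
\]
By \eqref{e:weaker} and Theorem \ref{t:nta}(b) for $\Omega=\Omega_1$, the set $E=\{x:\int_0^1\Lambda(x,r)^2\frac{dr}r<\infty\}$ is $n$-rectifiable.

Assume now that $n\geq2$ and that $\Omega_1\cup\Omega_2$ satisfies the CDC. By Theorem \ref{t:known}, almost every tangent point lies in $E$. For the converse we need two further results. By Lewis' theorem \cite{Lew}, there is $s\in(n-1,n)$ such that
\[
\capp_s\big(\bar B(z,r)\setminus(\Omega_1\cup\Omega_2)\big)\gtrsim r^s
\]
for $z\in\partial\Omega_1\cup\partial\Omega_2$ and small $r$. The second is the slicing theorem of \cite[Section 1.2]{FTV1}. Let $s>1$, and let $\Gamma$ be a Lipschitz graph through $0$ with slope at most $\tau$. Let $B\subset B(0,1)$ be a ball of radius at most $1/10$ with $\dist(B,\Gamma)\geq100\tau$. Then, for compact sets $K\subset B$ and $F'\subset\Gamma\cap\bar B(0,1)$,
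\begin{equation}\label{e:slice}
\capp_s(K)\,\HH^n(F')^2\lesssim_\tau\int_{F'}\int_0^\infty\capp_{s-1}(K\cap S(y,t))\,dt\,d\HH^n(y).
\end{equation}

Let $F\subset E$ be a compact subset of a $C^1$ hypersurface on which $\int_0^\rho\Lambda^2\frac{dr}r\to0$ uniformly as $\rho\to0$. Let $x$ be a density point of $F$, with tangent plane $\R^n$. Almost every point of $E$ is of this kind, and \eqref{e:L1} holds at $x$.

Suppose that points $z_j\in\partial\Omega_1\cup\partial\Omega_2$ tend to $x$ inside a cone $\{|(z-x)^\perp|>c|z-x|\}$. Blow up at $x$ with $r_j=2|z_j-x|$. We may assume $f_j\to\chi$ in $L^1_{\rm loc}$. In the rescaled picture, apply \eqref{e:slice} to $K_j=\bar B(z_j,c/20)\setminus(\Omega_1\cup\Omega_2)$ and $F_j\cap\bar B(0,1)$. It shows that the pairs $(y,t)$ with
\begin{equation}\label{e:bigslice}
\capp_{s-1}(K_j\cap S(y,t))\gtrsim1
\end{equation}
have measure bounded below. They all satisfy $t\approx1$. By Chebyshev's inequality we can pick such pairs $(y_j,t_j)$ so that $\Lambda(y_j,t_j)\to0$ and $\Omega_1\cap S(y_j,t_j)$, moved to $\bS^n$, tends in measure to the upper hemisphere.

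Let $u_{1,j},u_{2,j}\in H^1(\bS^n)$ be non-negative normalised first eigenfunctions of the two spherical open sets, extended by zero. Any weak limit of $u_{1,j}$ has norm $1$ in $L^2$, vanishes on the lower hemisphere, and has energy at most $n$. So it is the first eigenfunction of the upper hemisphere, and the convergence is strong. The same argument applies to $u_{2,j}$ and the lower hemisphere. Thus
\[
u_{1,j}+u_{2,j}\to c_n|\theta^\perp|\quad\text{in }H^1(\bS^n).
\]
By \eqref{e:bigslice}, the slice of $K_j$, moved to $\bS^n$, carries a probability measure $\nu_j$ with bounded $(s-1)$-energy. As $s-1>n-2$, these measures are bounded in $H^{-1}(\bS^n)$. The pairing of $\nu_j$ with $u_{1,j}+u_{2,j}$ is zero, whereas $\int|\theta^\perp|\,d\nu_j\gtrsim1$. This is a contradiction.

Hence every cone of the above form misses $\partial\Omega_1\cup\partial\Omega_2$ near $x$. By \eqref{e:L1}, one half of it lies in $\Omega_1$ and the other does not meet $\Omega_1$. The complement of $\Omega_1\cup\Omega_2$ has density zero at $x$, because $\ve_n\lesssim\Lambda^{1/2}$. So the second half lies in $\Omega_2$, and $x$ is a tangent point. \qed

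\end{document}
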